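# A proof of the clustered Hajós conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every graph with no subdivision of $K_{s+1}$ can be coloured from arbitrary lists of size $s$ so that all monochromatic components have size bounded in terms of $s$. The number of colours is optimal. The best previous bound was $4s-5$, for ordinary colouring. The same proof determines the clustered list chromatic number of every minor-closed class.

## 1. Introduction

A colouring has *clustering* $\eta$ if every monochromatic component has at most $\eta$ vertices. A graph is *$s$-choosable with clustering $\eta$* if it has such a colouring from every assignment of lists of size $s$.

Hajós conjectured that graphs with no $K_{s+1}$-subdivision are properly $s$-colourable. Catlin [3] disproved this, and Erdős and Fajtlowicz [11] showed that $\Omega(s^2/\log s)$ colours may be needed. The clustered version of the conjecture asks whether $s$ colours suffice with bounded clustering. The following was known.

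* At least $s$ colours are needed, even for graphs of treewidth at most $s-1$ (see [7, 9]).
* Liu and Wood [15] proved that $4s-5$ colours suffice for $s\ge2$. This is still the bound quoted in December 2026 [24]. They also proved that $s+1$ colours suffice if a fixed minor is excluded as well, and that lists of size $s$ suffice if the treewidth is bounded.
* For the smaller class of $K_{s+1}$-minor-free graphs, Dujmović, Esperet, Morin and Wood [7] proved that $s$ colours suffice. Dvořák and Norin [8] proved the list version for $s\le8$. They announced it for all $s$ in 2017, but to my knowledge that proof has not appeared.

We settle the clustered Hajós conjecture, in its list form.

**Theorem 1.** For every $s\ge1$ there is $\eta$ such that every graph with no $K_{s+1}$-subdivision is $s$-choosable with clustering $\eta$.

Let $I_{s-1}+P_\ell$ consist of a path on $\ell$ vertices and $s-1$ further vertices adjacent to all vertices of the path.

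**Theorem 2.** A minor-closed class is $s$-choosable with bounded clustering if and only if, for some $\ell$, it contains neither $K_{s,\ell}$ nor $I_{s-1}+P_\ell$.

Dvořák and Norin [8] proved necessity, and proved sufficiency for classes of bounded treewidth. Theorem 2 is the list-colouring consequence of their conjecture on islands; we do not prove the conjecture on islands itself. Theorem 2 also extends the main theorem of [7] to list colouring.

**Method.** We start from the key idea in Erde and Weißauer's proof [10] of the Grohe–Marx structure theorem [13]. Vertices that cannot be separated from a large clique minor are the branch vertices of a topological clique, and a minimum separation pointing to a clique minor carries a rooted clique model.

After reducing to essentially $s$-connected graphs (Section 2), we use this idea to eliminate large clique minors altogether (Section 3). We then show that all small dense sets can be hit by a set $X$ whose rooted minors have bounded treewidth (Section 4). Finally we colour the graph (Section 5), using the islands of [8, 12] away from $X$ and the light edges of [9, 18] at $X$.

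### Notation and tools

Graphs are finite and simple. We write $N(A)$ for the set of vertices outside $A$ with a neighbour in $A$, and $N[A]=A\cup N(A)$. A vertex set is *connected* if it induces a non-empty connected graph.

A *separation* is a pair $(A,B)$ with $A\cup B=V(G)$ and no edge between $A\setminus B$ and $B\setminus A$. Its *separator* is $A\cap B$, and its *order* is $|A\cap B|$.

A *model* of $H$ consists of disjoint connected *branch sets*, one for each vertex of $H$, with an edge between two of them whenever the corresponding vertices are adjacent. If every branch set meets $X$, then $H$ is an *$X$-rooted minor*. A *$J$-based model* is a model of $K_{|J|}$ with one vertex of $J$ in each branch set.

For $v\notin B$, a *$k$-fan from $v$ to $B$* consists of $k$ paths from $v$ to $B$ that share only $v$ and meet $B$ only in their last vertices, called the *ends* of the fan.

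We use the following known results. The Flat Wall Theorem is stated in Section 4.

**(T1)** [17] For every $m$ there is a positive integer $\delta$ such that every $K_m$-minor-free graph on $n$ vertices has at most $\delta n$ edges.

**(T2)** ([2]; see [8, Section 3].) For all $m$ and $\varepsilon>0$ there is $c$ such that every $K_m$-minor-free graph on $n$ vertices has a set of at most $\varepsilon n$ vertices whose deletion leaves only components of size at most $c$.

**(T3)** [5] For all $w,d$ there is $q$ such that every graph of treewidth at most $w$ and maximum degree at most $d$ has a vertex partition into sets of size at most $q$ whose quotient graph is a forest.

**(T4)** [19] If there is a fan from $v$ to $B$ with end set $Q$, and a $k$-fan from $v$ to $B$ with $k\ge|Q|$, then there is a $k$-fan from $v$ to $B$ whose end set contains $Q$.

**(T5)** ([21]; see [10, Lemma 7].) Let $J\subseteq V(H)$, and let $H^J$ arise from $H$ by making $J$ a clique. Take a model of $K_m$ in $H^J$ with $m\ge2|J|$. If $H$ has no separation $(A,B)$ of order less than $|J|$ with $J\subseteq A$ and a branch set contained in $B\setminus A$, then $H$ has a $J$-based model.

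**(T6)** [22, 23] Let $c_1,\dots,c_4$ be distinct vertices of $H$, and suppose no $c_1$–$c_3$ path is disjoint from a $c_2$–$c_4$ path. Then there are sets $A_1,\dots,A_p$ avoiding $c_1,\dots,c_4$, each with $|N(A_i)|\le3$, such that $H-\bigcup A_i$ is planar.

**In Sections 2–5, $s\ge4$ is fixed, and all constants may depend on $s$.**

## 2. Irreducible pairs

A *pair* $(G,S)$ is a graph $G$ with a set $S$ of at most $s-1$ vertices. It is *$\eta$-extendable* if, for every colouring of $S$ and all lists of size $s$ on $G-S$, the graph $G-S$ has a list colouring with clustering $\eta$ in which no vertex has the colour of a neighbour in $S$. It is *irreducible* if $|N(A)|\ge s$ for every non-empty proper subset $A$ of $V(G)\setminus S$.

The first reduction is similar to the treatment of small clique-sums in [7].

**Lemma 3.** Let $\mathcal G$ be closed under induced subgraphs. If every irreducible pair $(G,S)$ with $G\in\mathcal G$ is $\eta$-extendable, then so is every pair with $G\in\mathcal G$.

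*Proof.* Use induction on $|V(G)\setminus S|$. If $(G,S)$ is not irreducible, take $\emptyset\ne A\subsetneq V(G)\setminus S$ with $|N(A)|\le s-1$. Apply induction to $(G-A,S)$, and then to $(G[N[A]],N(A))$ with the colours that $N(A)$ now has. No edge leaving $A$ is monochromatic, so the combined colouring is as required. ∎

**Lemma 4.** If $(G,S)$ is irreducible, $S\subsetneq B\subseteq V(G)$ and $v\notin B$, then there is an $s$-fan from $v$ to $B$.

*Proof.* Otherwise, by Menger's theorem, some set $Q\not\ni v$ with $|Q|<s$ meets all $v$–$B$ paths. The component of $G-Q$ containing $v$ avoids $B$, and so contradicts irreducibility. ∎

**Lemma 5.** Let $(G,S)$ be irreducible, and suppose $G$ has a $K_{s-1,t}$ subgraph.

1. If $t\ge s^2$, then $G$ contains a $K_{s+1}$-subdivision.
2. If $t\ge s\ell^2$ and $\ell\ge2$, then $G$ has a $K_{s,\ell}$ minor or an $I_{s-1}+P_\ell$ minor.

*Proof.* Let $Q$ and $U$ be the sides of sizes $s-1$ and $t$. By irreducibility, a component of $G-Q$ that avoids $S$ has vertex set $V(G)\setminus S$. So $G-Q$ has at most $s$ components, and one of them, $C$, contains at least $t/s$ vertices of $U$.

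For (1), take a shortest path in $C$ between two distinct vertices $u,u'$ of $U$. Use $Q\cup\{u,u'\}$ as branch vertices, and join the pairs in $Q$ through distinct vertices of $U\setminus\{u,u'\}$.

For (2), contract $C$ onto $U\cap V(C)$ and take a spanning tree. It has at least $\ell^2$ vertices, so it has $\ell$ leaves or a path on $\ell$ vertices. In the first case, contracting the non-leaves gives $K_{s,\ell}$. The second case gives $I_{s-1}+P_\ell$. ∎

An *$s$-star* is a subdivision of $K_{1,s}$.

**Lemma 6.** Let $0\le j\le s$ and $|Z^*|=s-j$. Let $F_1,\dots,F_{s^2}$ be $s$-stars in $G$ that are pairwise disjoint outside $Z^*$, each having every vertex of $Z^*$ as a leaf. Suppose that for all $1\le i<i'\le j+1$ there is a path from a leaf of $F_i$ to a leaf of $F_{i'}$. Suppose these paths are pairwise disjoint, avoid $Z^*$, and have no internal vertex in any of the stars. Then $G$ contains a $K_{s+1}$-subdivision.

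*Proof.* The branch vertices are $Z^*$ and the centres of $F_1,\dots,F_{j+1}$. Join each pair in $Z^*$ through a different one of the remaining stars. There are enough, since $j+1+\binom{s-j}2\le s^2$. ∎

## 3. Eliminating large clique minors

**Proposition 7.** There is $m$ such that, if $(G,S)$ is irreducible and $G$ has a $K_m$ minor, then $G$ contains a $K_{s+1}$-subdivision.

In particular this applies to every $s$-connected graph, with $S$ any set of $s-1$ vertices. A related result for graphs of bounded degree appears in [4].

*Proof.* Put $k=s(s+1)$ and
$$p_0=0,\qquad p_{a+1}=p_a+(s+kp_a)+s^2\,2^{s+kp_a},\qquad M=s+kp_k,\qquad m=2M+1 .$$
Fix a model of $K_m$ in $G$, and suppose $G$ has no $K_{s+1}$-subdivision.

Call a separation $(A,B)$ *oriented* if $B\setminus A$ contains a branch set. In that case every branch set meets $B$, and every branch set avoiding $A\cap B$ lies in $B\setminus A$. Let $\rho(U)$ be the minimum order of an oriented separation $(A,B)$ with $U\subseteq A$, or $\infty$ if there is none. The function $\rho$ is monotone, $\rho(\emptyset)=0$, and $\rho(S)\le|S|$.

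The *join* and *meet* of $(A,B)$ and $(A',B')$ are $(A\cup A',B\cap B')$ and $(A\cap A',B\cup B')$. Their orders have the same sum as the original two orders. If the original separations are oriented and have order at most $M$, then some branch set avoids both separators, so the join and meet are oriented. Consequently
$$\rho(U'\cup Y)-\rho(U')\le\rho(U\cup Y)-\rho(U)\tag{1}$$
whenever $U\subseteq U'$ and $\rho(U'),\rho(U\cup Y)\le M$.

Write $(A,B)\le(A',B')$ if $A\subseteq A'$ and $B\supseteq B'$. If $\rho(U)\le M$, the separations attaining $\rho(U)$ are closed under joins, because their meets have order at least $\rho(U)$. So there is a greatest one, $\sigma(U)$.

If $U\subseteq U'$ and $\rho(U')\le M$, then $\sigma(U)\le\sigma(U')$. Indeed, their meet has order at least $\rho(U)$, so their join attains $\rho(U')$.

The first two claims follow the arguments of [10, Lemmas 8 and 11].

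**Claim 1.** *The set $V^*=\{v:\rho(N[v])<k\}$ contains all but at most $s$ vertices.*

Suppose $T$ is a set of $s+1$ vertices outside $V^*$. Form $H\supseteq G$ by blowing up each $b\in T$ into an independent set $J_b\ni b$ of $s$ twins. Let $J=\bigcup J_b$, so that $|J|=k$.

Suppose $H$ has a separation $(A,B)$ of order less than $k$ with $J\subseteq A$ and a branch set in $B\setminus A$. Some $J_b$ meets $A\setminus B$, and hence $N_G[b]\subseteq A$. Restricting the separation to $G$ gives $b\in V^*$, a contradiction.

By (T5), $H$ therefore has a $J$-based model. Write $J_b=\{x_{b,b'}:b'\in T\setminus\{b\}\}$, and join $x_{b,b'}$ to $x_{b',b}$ within their two branch sets. Identifying each $J_b$ with $b$ gives a $K_{s+1}$-subdivision in $G$. This proves the claim.

**Claim 2.** *If $(A,B)$ is oriented and has order $\rho(A)\le M$, then $G[B]$ has an $(A\cap B)$-based model.*

Put $J=A\cap B$. The intersections of the branch sets with $B$ form a model of $K_m$ in $G[B]^J$. Suppose $(A',B')$ is a separation of $G[B]$ of order less than $|J|$, with $J\subseteq A'$ and one of these intersections in $B'\setminus A'$. That branch set avoids $J$, so it lies entirely in $B'\setminus A'$. Then $(A\cup A',B')$ is an oriented separation of $G$ of order less than $\rho(A)$, which is impossible. Now (T5) proves the claim.

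**A greedy sequence.** Let $U_0=S$. For $i=1,\dots,p_k$, choose $v_i\in V^*$ maximising $\rho(U_{i-1}\cup N[v_i])$, and put
$$U_i=U_{i-1}\cup N[v_i],\qquad g_i=\rho(U_i)-\rho(U_{i-1}).$$
By (1) and induction, $g_i<k$ and $\rho(U_i)\le s+ki\le M$, and the sequence $(g_i)$ is non-increasing.

Also $g_i\ge1$. To see this, let $(A,B)=\sigma(U_{i-1})$. The set $B\setminus A$ contains at least $m-M>s$ branch sets, and so contains some $v\in V^*$. Since $(A,B)$ is the greatest separation attaining $\rho(U_{i-1})$, we have $\rho(U_{i-1}\cup N[v])>\rho(U_{i-1})$.

Hence $g_i$ has a constant value $g\ge1$ on one of the $k$ integer intervals $I=(p_a,p_{a+1}]$ with $0\le a<k$. Put $U=U_{p_a}$, $(A_0,B_0)=\sigma(U)$ and $Z=A_0\cap B_0$. Then $|Z|\le s+kp_a$. For every $I'\subseteq I$,
$$\rho\Big(U\cup\bigcup_{i\in I'}N[v_i]\Big)=|Z|+g|I'|.\tag{2}$$
Indeed, add the sets $N[v_i]$ in increasing order of $i$, and apply (1). Each increment is at most the increment of $N[v_i]$ over $U$, which is at most $g$ by the choice of $v_{p_a+1}$. It is at least the increment over $U_{i-1}$, which equals $g$.

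**Disjoint stars.** For $i\in I$ let $(A_i,B_i)=\sigma(U\cup N[v_i])\ge(A_0,B_0)$. By (2), each has order $|Z|+g$, and the join of any two has order at least $|Z|+2g$. So their meet has order at most $|Z|$, and must equal $\sigma(U)$. Thus
$$A_i\cap A_{i'}=A_0\quad\text{and}\quad B_i\cup B_{i'}=B_0\qquad(i\ne i').$$
In particular, each vertex of $Z$ lies outside at most one $B_i$. After discarding at most $|Z|$ indices, we keep at least $s^22^{|Z|}$ indices with $Z\subseteq B_i$.

For each remaining $i$, put $Q_i=(A_i\cap B_i)\setminus Z$ and $D_i=A_i\setminus(A_0\cup B_i)$. Then $|Q_i|=g$. The sets $D_i\cup Q_i=A_i\setminus A_0$ are pairwise disjoint. Also $N[D_i]\subseteq A_i\cap B_0$, so $N(D_i)\subseteq Z\cup Q_i$.

We check that $v_i\in D_i$. If $v_i\in B_i$, then deleting it from $B_i$ gives an oriented separation of smaller order, because $N[v_i]\subseteq A_i$. So $v_i\notin B_i$, and in particular $v_i\notin Z$. If $v_i\in A_0\setminus Z$, then $N[v_i]\subseteq A_0$, contrary to (2) and $g\ge1$.

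Lemma 4 gives an $s$-fan from $v_i$ to $V(G)\setminus D_i$. Its ends lie in $Z\cup Q_i$. Choose a set $I'$ of $s^2$ indices whose fans have the same set $Z^*$ of ends in $Z$.

Let $(A,B)$ be the join of the $(A_i,B_i)$ with $i\in I'$. Its separator, like that of each partial join, lies in $J=Z\cup\bigcup_{i\in I'}Q_i$, and $|J|=|Z|+gs^2\le M$. Hence $(A,B)$ is oriented. By (2), $\rho(A)\ge|J|$. So $A\cap B=J$, and Claim 2 gives a $J$-based model in $G[B]$.

This model links any disjoint pairs of vertices of $J$ by disjoint paths whose interiors avoid $J$ and all $D_i$ with $i\in I'$. Lemma 6 now gives a $K_{s+1}$-subdivision, a contradiction. ∎

## 4. Hitting the small dense sets

Call $K\subseteq V(G)$ *sparse* if, for every $T\subseteq V(G)\setminus K$, the number of edges with one end in $K$ and the other in $K\cup T$ is at most
$$(s-1)|K|+3|T|.$$
Otherwise $K$ is *dense*. A planar graph on $n$ vertices has at most $3n$ edges, which gives the following.

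> **(∗)** If $Z\cap K=\emptyset$, every vertex of $K$ has at most $s-4$ neighbours in $Z$, and $G[N[K]\setminus Z]$ is planar, then $K$ is sparse.

**Proposition 8.** For all $m,c,\ell$ there is $w$ with the following property. Let $(G,S)$ be irreducible, with $G$ $K_m$-minor-free. Suppose that $G$ has no $K_{s+1}$-subdivision, or that $G$ has no $I_{s-1}+P_\ell$ minor. Then there is $X\subseteq V(G)\setminus S$ such that

1. $X$ meets every dense connected set $K\subseteq V(G)\setminus S$ with $|K|\le c$, and
2. every $X$-rooted minor of $G-S$ has treewidth at most $w$.

We use walls as in [14]. An *$r$-wall* $W$ is a subdivision of the elementary $r$-wall. It is a plane graph of maximum degree three, formed by $r$ horizontal paths (*rows*) and $r$ vertical paths (*columns*). Its outer cycle $O$ contains four *corners* $c_1,\dots,c_4$, listed clockwise from the top left.

If $W$ lies in a graph $H$, its *compass* consists of $O$, the component of $H-V(O)$ containing $W-V(O)$, and all edges between the two. The wall is *flat* in $H$ if its compass has no disjoint $c_1$–$c_3$ and $c_2$–$c_4$ paths. We need only the following weak form of the Flat Wall Theorem.

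**(T7)** ([21, (9.8)]; see [14].) For every $m$ there is $\alpha$ such that for every $r$ there is $r_0$ with this property. If $H$ is $K_m$-minor-free and contains an $r_0$-wall $W_0$, then there are $Z_0\subseteq V(H)$ with $|Z_0|\le\alpha$ and an $r$-wall $W\subseteq W_0-Z_0$ that is flat in $H-Z_0$.

*Proof of Proposition 8.* Take $\alpha$ from (T7), and put
$$z=\alpha+s,\qquad h=c+4,\qquad \nu=(c+1)z+2^z\max\{s^2,\ell\},\qquad r=(2h+3)(\nu+2).$$
Take $r_0$ from (T7). By the grid theorem [20], there is $w$ such that every graph of treewidth greater than $w$ has the elementary $r_0$-wall as a minor.

Let $\mathcal K$ be a maximal family of pairwise disjoint dense connected subsets of $V(G)\setminus S$ of size at most $c$. Let $X=\bigcup\mathcal K$. Then the first conclusion holds. Suppose the second fails. We will find both a $K_{s+1}$-subdivision and an $I_{s-1}+P_\ell$ minor.

The elementary $r_0$-wall is an $X$-rooted minor of $G-S$. Fix one edge of $G$ for each of its edges, and in each branch set take a minimal tree joining the ends of the fixed edges. This gives an $r_0$-wall $W_0$ whose degree-three vertices $y$ lie in distinct branch sets $B_y$. Each $B_y$ meets $X$, and every cycle of $W_0$ meeting $B_y$ contains $y$.

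Apply (T7) to $G-S$, and add $S$ to the deleted set. We obtain $Z\supseteq S$ with $|Z|\le z$, and an $r$-wall $W\subseteq W_0$ that is flat in $G_0=G-Z$. Let $\Omega$ be its compass.

**Step 1: disjoint regions.** Put $a=h+5$, and $b_i=(2h+3)i$ for $1\le i\le\nu$. For $1\le d\le h$, let $C_i^d$ be the rectangular cycle of $W$ formed by rows $a-d$ and $a+1+d$ and columns $b_i-d$ and $b_i+1+d$. Its *inside* and *outside* are the two components of $W-V(C_i^d)$. For fixed $i$, these cycles are disjoint and nested. The cycles $C_i^h$ bound disjoint discs, arranged from left to right.

For $C=C_i^d$, define four disjoint paths $L_1,\dots,L_4$ in $W$ from $c_1,\dots,c_4$ to $C$. Each runs along the top or bottom row, and then along a column until it first meets $C$. The two left corners use column $b_i$, and the two right corners use column $b_i+1$.

Let $R_i^d$ be the vertex set of the component of $G_0-V(C)$ containing the inside of $C$. We claim that *$R_i^d$ avoids the outside of $C$*.

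Otherwise take a minimal path in $G_0-V(C)$ from the inside to the outside. Its interior avoids $W$, so it lies in $\Omega$. Extend it through the outside until it first meets one of $L_1,\dots,L_4$, say $L_1$; the other cases are symmetric. Let $D$ be the subpath of $C$ in which the column of $L_3$ crosses the bottom side of $C$. Then $D$ has a neighbour in the inside.

We obtain a $c_1$–$c_3$ path by following $L_1$, the extended path, the inside of $C$, then $D$ and $L_3$. It is disjoint from $L_2\cup(C-V(D))\cup L_4$, which contains a $c_2$–$c_4$ path. This contradicts flatness and proves the claim.

It follows that
$$N_{G_0}[R_i^d]\subseteq R_i^d\cup V(C_i^d)\subseteq R_i^{d+1}\qquad(d<h).\tag{3}$$
It also follows that the connected graphs $H_i=G_0[R_i^h\cup V(C_i^h)]$ are pairwise disjoint, and that $H_i$ avoids the outside of $C_i^h$. Every edge of $G_0$ with an end in $R_i^h$ belongs to both $H_i$ and $\Omega$.

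The ends of $L_1,\dots,L_4$ on $C_i^h$ are the *terminals* $\mathrm{NW}_i,\mathrm{NE}_i,\mathrm{SE}_i,\mathrm{SW}_i$. Columns $b_i$ and $b_i+1$ give four disjoint paths in $H_i$ from the terminals to any $C_i^d$.

**Step 2: small cuts are local.** A *pocket at $i$* is a connected set $A\subseteq R_i^h$ that meets $R_i^{h-3}$ and has $|N_{G_0}(A)|\le3$.

> **(∗∗)** Let $F=\Omega$ and $T$ be the set of corners, or let $F=H_i$ and $T$ be a set of its terminals. Suppose $A$ is connected in $F$, meets $R_i^{h-3}$, avoids $T$, and has $|N_F(A)|<|T|$. Then $A$ is a pocket at $i$, and $N_{G_0}(A)=N_F(A)$.

It suffices to show that $A\subseteq R_i^h$. If not, then $A$ meets each of the four disjoint cycles $C_i^{h-3},\dots,C_i^h$. One of them avoids $N_F(A)$, and so lies in $A$. There are $|T|$ disjoint paths in $F$ from this cycle to $T$, and one of these also avoids $N_F(A)$. Thus $A$ meets $T$, a contradiction.

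**Step 3: a dense set yields a star.** Call $i$ *good* if $R_i^c$ contains a dense set.

For each $i$, choose a degree-three vertex $y_i$ of $W$ inside $C_i^1$. Choose $x_i\in B_{y_i}\cap X$, and let $K_i\in\mathcal K$ contain $x_i$. For all but at most $(c+1)z$ indices, both $B_{y_i}$ and $K_i$ avoid $Z$. For such an index $x_i\in R_i^1$, since $B_{y_i}$ avoids $C_i^1$. Then (3) gives $K_i\subseteq R_i^c$. So at least $2^z\max\{s^2,\ell\}$ indices are good.

**Claim.** *For each good $i$ there are $j\le3$ and $Z_i\subseteq Z$ with $|Z_i|=s-j$ such that, for every set $T$ of $j$ terminals of $H_i$, the graph $G[V(H_i)\cup Z_i]$ contains an $s$-star with leaf set $Z_i\cup T$.*

We choose $j$ and a centre $v\in R_i^{h-3}$ in one of two ways.

*Case A: there is a pocket at $i$.* Choose a pocket $A$ for which $j=|N_{G_0}(A)|$ is minimum, and take $v\in A\cap R_i^{h-3}$.

*Case B: there is no pocket at $i$.* Apply (T6) to $\Omega$. By (∗∗), no component of any of the resulting sets meets $R_i^{h-3}$. So $G[R_i^{h-3}]$ is planar. Let $K\subseteq R_i^c$ be dense. By (3), $N[K]\setminus Z\subseteq R_i^{c+1}=R_i^{h-3}$. By (∗), some $v\in K$ has at least $s-3$ neighbours in $Z$. Put $j=3$.

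In both cases, $H_i$ has a $j$-fan from $v$ to any set $T$ of $j$ terminals. Otherwise Menger's theorem and (∗∗) give a pocket with fewer than $j$ neighbours in $G_0$. In Case B, adding $s-3$ fixed edges from $v$ to $Z$ proves the claim.

In Case A, put $Q=N_{G_0}(A)$. Since $T\cap A=\emptyset$ and $|Q|=j$, each path of the fan contains exactly one vertex of $Q$. So the fan consists of a fan from $v$ to $V(G)\setminus A$ with end set $Q$, followed by $j$ disjoint $Q$–$T$ paths in $H_i-A$.

By Lemma 4 and (T4), $G$ has an $s$-fan from $v$ to $V(G)\setminus A$ whose end set contains $Q$. Fix one, independently of $T$. Its other $s-j$ ends form a set $Z_i\subseteq Z$. Appending the $Q$–$T$ paths proves the claim.

**Step 4: linking the stars.** Choose $\max\{s^2,\ell\}$ good indices with the same set $Z_i=Z^*$, and put $j=s-|Z^*|\le3$. Renumber them $1,2,\dots$ from left to right, and ignore all other indices.

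We link the first four regions as in the table. A link at *level $e$* follows the columns of its two terminals away from the regions, and joins them along row $a-h-e$ (above) or row $a+1+h+e$ (below).

| Side | Level 1 | Level 2 | Level 3 |
|---|---|---|---|
| above | $\mathrm{NE}_1\mathrm{NW}_2$ and $\mathrm{NE}_3\mathrm{NW}_4$ | $\mathrm{NW}_1\mathrm{NW}_3$ | |
| below | $\mathrm{SE}_2\mathrm{SW}_3$ | $\mathrm{SW}_2\mathrm{SW}_4$ | $\mathrm{SE}_1\mathrm{SE}_4$ |

On each side, the column intervals of any two links are disjoint or strictly nested, with the outer link at the higher level. So the six links are disjoint. By Step 1, their interiors avoid every $H_i$. There is one link for each pair of the four regions.

Keep only the links among the first $j+1$ regions. These use $j$ terminals in each of those regions. Apply the Claim with these terminals, and with arbitrary sets of $j$ terminals in the other regions. Lemma 6 gives a $K_{s+1}$-subdivision.

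Finally, each of $H_1,\dots,H_\ell$ is connected and contains a neighbour of every vertex of $Z^*$, where $|Z^*|\ge s-3$. Join consecutive regions along row $a$. The top row, with the column segments above the terminals $\mathrm{NW}_i$, is a further connected set adjacent to all $\ell$ regions. The bottom row gives another in the same way. This yields an $I_{s-1}+P_\ell$ minor and completes the contradiction. ∎

## 5. Colouring

The next lemma combines the use of tree-partitions in [1] with Liu and Wood's device of blocking one colour at a time [16].

**Lemma 9.** For all $w,d$ there is $\zeta$ with the following property. Let $H$ have treewidth at most $w$ and maximum degree at most $d$, and let $L$ assign lists of size $s$. Then one can choose a colour $f(x)$ for each vertex $x$ so that every colouring from the lists $L(x)\setminus\{f(x)\}$ has clustering $\zeta$.

*Proof.* Take a partition as in (T3), root each tree of the quotient forest, and put $p=qs$. The forest has maximum degree at most $qd$.

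For each part $B$ whose depth is divisible by $p$, enumerate the colours in the lists of its vertices as $\gamma_0,\dots,\gamma_{p-1}$, allowing repetition. For $0\le i<p$, set $f(x)=\gamma_i$ on all descendant parts exactly $i$ levels below $B$.

The parts meeting a monochromatic component form a subtree. Suppose it contains a downward path with $2p$ nodes. Then it contains a part $B$ of depth divisible by $p$, and a descendant of $B$ at each of the next $p-1$ levels. The colour of the component is some $\gamma_i$ in the enumeration for $B$, and this colour is forbidden $i$ levels below $B$. This is a contradiction. So $\zeta=q(qd+1)^{2p}$ suffices. ∎

**Proposition 10.** For all $m,t$ there is $c$ such that for every $w$ there is $\eta$ with the following property. Let $(G,S)$ be a pair, where $G$ has no $K_m$ minor and no $K_{s-1,t}$ subgraph. If some $X\subseteq V(G)\setminus S$ satisfies both conclusions of Proposition 8 with parameters $c,w$, then $(G,S)$ is $\eta$-extendable.

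*Proof.* Take $\delta$ from (T1), and put
$$\beta=\delta+4^\delta t,\qquad\lambda=1+3\delta(1+\beta),\qquad\Delta=8\delta\lambda,\qquad n_0=4\lambda s.$$
Take $c$ from (T2) with $\varepsilon=1/(4\lambda)$. None of these constants depends on $w$.

**Claim.** *Every subgraph $G'$ of $G$ that contains $S$ and has $n\ge n_0$ vertices contains one of the following, where degrees and neighbours are taken in $G'$:*

* **(a)** *an edge of $G'-S$ with an end in $X$ and both ends of degree at most $\Delta$;*
* **(b)** *a vertex of $X$ of degree at most $s-2$;*
* **(c)** *a connected set $I$ of size at most $c$, disjoint from $S\cup X$, in which every vertex has at most $s-1$ neighbours outside $I$.*

Suppose not. Let $Y$ consist of $S$, the vertices of degree greater than $\Delta$, and a set given by (T2). Then
$$|Y|\le s+\frac{2\delta n}{\Delta}+\varepsilon n\le\frac{3n}{4\lambda}.\tag{4}$$
Let $K$ be the vertex set of a component of $G'-Y$, so $|K|\le c$. We show that
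$$\text{some vertex of $K$ has at least $s-1$ neighbours in $Y$, and }\ |K|\le3|N_{G'}(K)|.\tag{5}$$

If $K$ contains some $x\in X$, then $K=\{x\}$ because (a) fails. Then (5) holds because (b) fails.

Now suppose $K\cap X=\emptyset$, so that $K$ is sparse in $G$. The first part of (5) holds because (c) fails. For the second we use an argument from [8]. For $I\subseteq K$, let $e(I)$ count the edges of $G'$ with an end in $I$.

If $e(K)<s|K|$, take a minimal $I\subseteq K$ with $e(I)<s|I|$. It is non-empty. Each of its vertices has at most $s-1$ neighbours outside $I$, since otherwise that vertex could be removed. A component of $G'[I]$ then satisfies (c). Therefore
$$s|K|\le e(K)\le(s-1)|K|+3|N_{G'}(K)|,$$
which proves (5).

Next, as in [9, 18], at most $\beta|Y|$ vertices outside $Y$ have $s-1$ or more neighbours in $Y$. To see this, assign as many of them as possible to distinct pairs of their neighbours in $Y$. The assigned pairs are the edges of a minor $F$ of $G$ with vertex set $Y$, so at most $\delta|Y|$ vertices are assigned. Each unassigned vertex is a common neighbour of an $(s-1)$-clique of $F$. The graph $F$ is $2\delta$-degenerate, so it has at most $4^\delta|Y|$ non-empty cliques. Each $(s-1)$-set has fewer than $t$ common neighbours, and the bound follows.

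By (5), $G'-Y$ therefore has at most $\beta|Y|$ components. Contracting them and applying (T1) gives
$$n-|Y|=\sum_K|K|\le3\sum_K|N_{G'}(K)|\le3\delta(1+\beta)|Y|.$$
Thus $n\le\lambda|Y|$, contrary to (4). This proves the claim.

**Dismantling $G$.** While at least $n_0$ vertices remain, delete an edge as in (a), a vertex as in (b), or a set as in (c). Call the edges deleted under (a) *light*. Every vertex is incident with at most $\Delta$ light edges, because its degree was at most $\Delta$ when the first of them was deleted.

The singletons deleted under (b), the sets deleted under (c), and the set $I_0$ of vertices left outside $S$ at the end are the *parts*. They partition $V(G)\setminus S$, and $|I_0|<n_0$.

The *parents* of a deleted vertex are its neighbours outside its part at the moment of deletion. The parents of a vertex of $I_0$ are its neighbours in $S$. Each vertex has at most $s-1$ parents, and each vertex of $X'=X\setminus I_0$ has at most $s-2$. Every edge not contained in $S$ is light, lies within a part, or joins a vertex to one of its parents.

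**Choosing forbidden colours.** If a part of type (c) is joined to $X'$ by a light edge, assign it to one vertex of $X'$ to which it is so joined. For $x\in X'$, let $B_x$ consist of $x$ and the parts assigned to it. These sets are disjoint and connected in $G-S$, and have size at most $1+\Delta c$.

Let $H$ be the graph on $X'$ in which distinct $x,x'$ are adjacent if a light edge joins $B_x$ to $B_{x'}$. It is an $X$-rooted minor of $G-S$, so its treewidth is at most $w$. Its maximum degree is at most $d=\Delta(1+\Delta c)$.

The square $H^2$ has maximum degree at most $d^2$. Its treewidth is less than $(w+1)(d+1)$, as is seen by replacing each bag by its closed neighbourhood. Apply Lemma 9 to $H^2$ and the given lists, obtaining $\zeta$ and $f$.

**The colouring.** Colour $I_0$ first, and then the other parts in reverse order of deletion. Give each vertex a colour from its list that differs from the colours of its parents. For $x\in X'$, avoid $f(x)$ as well. At most $s-1$ colours are excluded at each vertex, so this is possible.

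No edge between $S$ and $G-S$ is monochromatic. Every monochromatic edge of $G-S$ is light or lies within a part.

Let $C$ be a monochromatic component of $G-S-I_0$. If $C$ avoids $X'$, then it has no light edge, so it lies in one part and has at most $c$ vertices.

Otherwise, consider a path in $C$ with both ends in $X'$ and no internal vertex in $X'$. It is either a single light edge, or has its interior in one part of type (c) that is joined to both ends by light edges. In both cases its ends are adjacent in $H^2$. So $V(C)\cap X'$ is connected in $H^2$, and has at most $\zeta$ vertices by Lemma 9. Every part of type (c) meeting $C$ is joined by a light edge to $V(C)\cap X'$. Hence, in either case,
$$|V(C)|\le\eta_0:=\zeta(1+\Delta c).$$

At most $n_0\Delta$ monochromatic edges leave $I_0$, since all of them are light. So the colouring of $G-S$ has clustering $\eta=n_0(1+\Delta\eta_0)$. ∎

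## 6. Proofs of the theorems

*Proof of Theorem 1.* For $s\le3$, graphs with no $K_{s+1}$-subdivision are $(s-1)$-degenerate, and so properly $s$-choosable. This is trivial for $s\le2$ and is Dirac's theorem [6] for $s=3$.

Let $s\ge4$. Choose the constants in this order: $m$ from Proposition 7; $t=s^2$; $c$ from Proposition 10; $w$ from Proposition 8, with $\ell=2$; and $\eta$ from Proposition 10.

Let $(G,S)$ be irreducible, where $G$ has no $K_{s+1}$-subdivision. By Proposition 7, $G$ has no $K_m$ minor. By Lemma 5, it has no $K_{s-1,t}$ subgraph. Proposition 8 supplies $X$, and Proposition 10 shows that $(G,S)$ is $\eta$-extendable. By Lemma 3, $(G,\emptyset)$ is $\eta$-extendable for every graph $G$ with no $K_{s+1}$-subdivision. ∎

*Proof of Theorem 2.* Necessity is proved in [8]. For sufficiency we may assume $\ell\ge2$. If $s\le3$, then $I_{s-1}+P_\ell$ is planar. The class then has bounded treewidth [20], and the result is in [8].

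For $s\ge4$, repeat the proof of Theorem 1 with $m=s+\ell$, $t=s\ell^2$ and the given $\ell$. Graphs in the class have no $K_m$ minor, since they have no $K_{s,\ell}$ minor. Irreducible pairs have no $K_{s-1,t}$ subgraph, by Lemma 5(2). Propositions 8 and 10 and Lemma 3 finish the proof. ∎
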